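\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cX{\mathcal X}
\def\R{\mathbb R}\def\Q{\mathbb Q}\def\QK{\mathbb Q_{\mathcal K}}
\def\p{\partial}\def\ve{\varepsilon}\def\ls{\lesssim}\def\la{\lessapprox}
\def\La{\Lambda}\def\om{\omega}\def\Id{\mathrm{Id}}
\def\dive{\operatorname{div}}\def\curl{\operatorname{curl}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\newcommand{\w}[1]{\langle {#1}\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Euler--Poisson system in exterior domains]{Global smooth solutions of the 2-D Euler--Poisson system in exterior domains}
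\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Small irrotational perturbations of the rest state of the electron Euler--Poisson system are known to remain smooth in $\R^3$ and in $\R^2$. Whether the planar result survives the presence of a solid body has been open. The solutions decay only at the non-integrable rate $t^{-1}$, and the usual cutoff argument loses a logarithm which the energy estimates cannot afford. We prove global existence, the sharp decay rate and scattering for small neutral potential flows outside an impermeable insulating obstacle, with no symmetry, damping or viscosity. The obstacle may be any one whose cutoff resolvent is polynomially bounded, in particular any nontrapping one. The proof rests on two divergence structures coming from the momentum balance, a good unknown which removes the quadratic terms, and pointwise estimates without logarithmic loss for the 2-D Klein--Gordon equation.
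\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the initial boundary value problem for the 2-D Euler--Poisson system of an electron fluid in a fixed uniform ion background,
\begin{equation}\label{EP}
\left\{
\begin{aligned}
&\p_t\rho+\dive((1+\rho)v)=0, &&(t,x)\in[0,\infty)\times\cK,\\
&\p_tv+v\cdot\nabla v+\nabla h(\rho)=E, &&(t,x)\in[0,\infty)\times\cK,\\
&E=\nabla\phi\in L^2(\cK),\quad \Delta\phi=\rho, &&(t,x)\in[0,\infty)\times\cK,\\
&v\cdot\nu=E\cdot\nu=0, &&(t,x)\in[0,\infty)\times\p\cK,\\
&(\rho,v)(0,x)=(\rho_0,v_0)(x), &&x\in\cK.
\end{aligned}
\right.
\end{equation}
Here $1+\rho$ is the density, $v$ the velocity and $E$ the electric force. The enthalpy is given by $h(0)=0$ and $h'(\rho)=p'(1+\rho)/(1+\rho)$, where the pressure $p$ is smooth, $p'>0$, and $p'(1)=1$ by the choice of units. The obstacle $\cO$ is the closure of a bounded open set with smooth boundary, $\cK=\R^2\setminus\cO$ is connected, and $\nu$ is the unit normal pointing into $\cK$. Only to fix the notation, we take $\cO\subset\{|x|<1\}$.

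Let $R(\lambda)=(-\Delta_{\rm Neu}-\lambda^2)^{-1}$, $\im\lambda>0$, be the resolvent of the Neumann Laplacian on $\cK$. For $\chi_0\in C_c^\infty(\R^2)$, the operator $\chi_0R(\lambda)\chi_0$ continues meromorphically across $\R\setminus\{0\}$ and has no pole there (see \cite[Chapter 4]{DZ}). We assume that for some $M\ge0$ and every such $\chi_0$,
\begin{equation}\label{res}
\|\chi_0R(\lambda)\chi_0\|_{L^2\to L^2}\le C_{\chi_0}|\lambda|^M,\qquad\lambda\in\R,\ |\lambda|\ge1.
\end{equation}
For a nontrapping obstacle, for instance a strictly convex one, the left side is even $O(|\lambda|^{-1})$; see \cite{Vainberg,MS} and \cite[Theorem 4.43]{DZ}.

The data are neutral and potential:
\begin{equation}\label{data}
\rho_0=\dive A\quad\text{with}\quad A\cdot\nu|_{\p\cK}=0,\qquad v_0=\nabla\psi_0.
\end{equation}
Denote by $\QK$ the orthogonal projection of $L^2(\cK)$ onto gradients. Then $E(0)=\QK A$ and $\p_tE=-\QK((1+\rho)v)$, so the equations determine $\p_t^jv(0)$ from the data. We call the data compatible up to order $N-1$ if $\p_t^jv(0)\cdot\nu=0$ on $\p\cK$ for $0\le j\le N-1$.

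We prove the following.

\begin{theorem}\label{thm}
Assume \eqref{res} and let $m\ge1$. There is $N_0=N_0(m,M)$ such that for each $N\ge N_0$ there are $\ve_0,C>0$ with the following property. If the data \eqref{data} are compatible up to order $N-1$ and
\begin{equation}\label{small}
\|\w{x}^2A\|_{H^{N+1}(\cK)}+\|\w{x}^2v_0\|_{H^N(\cK)}\le\ve\le\ve_0,
\end{equation}
then \eqref{EP} has a unique global solution $U=(\rho,v,E)\in\bigcap_{j=0}^NC^j([0,\infty),H^{N-j}(\cK))$, and
\begin{equation}\label{thm:decay}
\sum_{|a|\le m}\|\p^aU(t)\|_{L^\infty(\cK)}\le C\ve\w{t}^{-1},\qquad
\sum_{|a|\le N}\|\p^aU(t)\|_{L^2(\cK)}\le C\ve\w{t}^{C\ve}.
\end{equation}
Moreover, there is a gradient field $E^+$ which solves $(\Box+1)E^+=0$ on $\R^{1+2}$ and satisfies
\begin{equation}\label{thm:scat}
\|U(t)-(\dive E^+,-\p_tE^+,E^+)(t)\|_{H^m(\cK)}\le C\ve\w{t}^{-1/2}\ln^{1/2}(2+t).
\end{equation}
\end{theorem}

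\begin{remark}
The rate $\w{t}^{-1}$ is optimal for every nonzero solution. The physical energy is conserved, and by \eqref{thm:scat} the part of it lying in $|x|\ge2t$ tends to zero. Hence $\liminf_{t\to\infty}t\|U(t)\|_{L^\infty}>0$.
\end{remark}

\begin{remark}
Every $\rho_0\in H^N(\cK)$ with bounded support and zero integral has the form \eqref{data}. For such localized densities, zero integral is necessary for $E\in L^2$. The compatibility conditions are nonlocal, but they have many solutions. Their linearization asks that finitely many of the traces $\p_\nu\Delta^l\phi(0)$ and $\p_\nu\Delta^l\psi_0$ vanish, and these traces can be prescribed freely. So for any $\phi_*,\psi_*\in C_c^\infty(\cK)$ and small $\eta$, the implicit function theorem gives compatible data $A=\eta\nabla\phi_*+O(\eta^2)$, $v_0=\eta\nabla\psi_*+O(\eta^2)$ with bounded support.
\end{remark}

\begin{remark}
The potential $\psi_0$ is single-valued, so the flow has no circulation around the obstacle. Vorticity, circulation and non-neutral data are not treated here. We make no attempt to compute $N_0$.
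\end{remark}

Let us recall what is known about small smooth solutions.

$\bullet$ In $\R^3$, Guo \cite{Guo} discovered that the electric field prevents the formation of shocks in small irrotational flows. The linearized system is a Klein--Gordon equation, whose decay rate $t^{-3/2}$ is integrable, and Shatah's normal form \cite{Shatah} applies. Germain, Masmoudi and Pausader \cite{GMP} removed the neutrality assumption.

$\bullet$ In $\R^2$, Jang \cite{Jang} treated radial flows, and Jang, Li and Zhang \cite{JLZ} constructed wave operators. The Cauchy problem was settled independently by Ionescu and Pausader \cite{IP} and by Li and Wu \cite{LW}. Both proofs analyze the cubic interactions by the Fourier transform and rely on translation invariance. The problem on $\R$ was solved by Guo, Han and Zhang \cite{GHZ}.

$\bullet$ In domains with a boundary, the published results on global smooth solutions without symmetry that we know of all use dissipation. See Guo and Strauss \cite{GS} for the damped system in a bounded domain with insulating walls, and Liu, Wu and Zhong \cite{LWZ} for the viscous system in 3-D exterior domains.

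$\bullet$ For 2-D quadratic quasilinear wave equations with null conditions, Hou, Yin and Yuan \cite{HYY} extended Alinhac's theorem \cite{Alinhac} to the Dirichlet problem outside a star-shaped obstacle. In \cite{HYY2} they obtained global solutions of the Neumann problem outside a convex obstacle for null forms of $Q_0$ type, with logarithmic losses in the decay estimates. For polytropic gases with no electric field, \cite{HYY2} gives a lifespan of at least $\ve^{-2+}$.

The global existence results in two dimensions compare as follows.

\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|}
\hline
 & Cauchy problem & Exterior domain\\
\hline
Wave equations with null conditions & \cite{Alinhac} & \cite{HYY,HYY2}\\
\hline
Euler--Poisson system & \cite{IP,LW} & Theorem \ref{thm}\\
\hline
\end{tabular}
\end{center}

Our plan comes from \cite{HYY}: write the nonlinearity in divergence form, remove the quadratic terms by a good unknown at the price of localized errors, and use a Littlewood--Paley decomposition to estimate localized sources without a logarithm. A decay rate $t^{-1}\ln t$ would bound the energy only by $\exp(C\ve\ln^2t)$, and the argument would not close. We have to overcome three difficulties, all caused by the non-integrability of $t^{-1}$.

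\medskip
{\bf $\bullet$ The logarithm produced by the boundary}
\smallskip

Extending the solution across $\p\cK$ creates a compactly supported source which is linear in the solution, hence of size $t^{-1}$. Duhamel's formula then leads to $\int_0^t\w{t-s}^{-1}\w{s}^{-1}ds\approx t^{-1}\ln t$. We choose the extension so that this source is a gradient $\nabla k$. We also show that it oscillates at the plasma frequency, in the sense that $(\p_t^2+1)k$ decays faster than $t^{-1}$. The first property gives a gain at low frequencies and the second at all others (Lemma \ref{lem:loc}). This is our counterpart of the estimate for compactly supported sources in \cite{HYY}.

\medskip
{\bf $\bullet$ Nonlocal cubic terms}
\smallskip

After the normal form, the cubic terms have $L^1$ norm $t^{-1}$, which produces another logarithm. For local Klein--Gordon equations it is removed by Lorentz boosts \cite{Klainerman,OTT}. As explained in \cite{LW}, a boost does not commute with the Riesz transforms in \eqref{EP}: the commutator behaves like $|\nabla|^{-1}\p_t$. We observe that Riesz transforms inside the cubic terms act only on $\dive S$ and on $\rho v$, up to localized terms, where
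\[
(\Box+1)E=\QK\dive S,\qquad \p_t(\rho v)=\dive S'
\]
and $S,S'$ are quadratic. In both cases the time derivative is a divergence, which cancels $|\nabla|^{-1}$. The obstacle only lets us bound one boost of the solution by $t^{1/2+}$, but this is enough (Lemma \ref{lem:cubic}).

\medskip
{\bf $\bullet$ Slow local decay for the Neumann problem}
\smallskip

The Neumann resolvent has a logarithmic singularity at $\lambda=0$, which corresponds to the local decay rate $t^{-1}$. Its singular part is constant in $x$. We therefore work only with gradient fields, for which the response to boundary data has an integrable kernel (Lemma \ref{lem:Neu}). There is a price: the obstacle bends even a constant field, so $\nabla v$ is as large as $v$ near $\p\cK$. We must thus prove the rate $t^{-1}$ for $v$ and $E$ themselves, whereas \cite{IP,LW} need it only after a derivative of positive order.

\medskip
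Section \ref{s2} contains the divergence structures and the good unknown, and Section \ref{s3} some standard tools. The linear estimates in the plane and in the exterior domain are proved in Sections \ref{s4} and \ref{s5}. In Section \ref{s6} we derive energy, weighted and boost estimates under a bootstrap assumption. Section \ref{s7} improves that assumption and completes the proof.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $\w{x}=(1+|x|^2)^{1/2}$, $B_r=\{|x|<r\}$, $\cK_r=\cK\cap B_r$. We fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$.
\item $\p=(\p_t,\p_1,\p_2)$, $\Box=\p_t^2-\Delta$, $\La=(1-\Delta)^{1/2}$, and $L=(L_1,L_2)$ with $L_j=t\p_j+x_j\p_t$.
\item $\Q=\nabla\Delta^{-1}\dive$ is the projection onto gradients in $\R^2$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$.
\item $P_j$, $j\le-1$, are the Littlewood--Paley projections to $|\xi|\approx2^j$, and $P_0=1-\sum_{j\le-1}P_j$.
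\item $\theta=1/20$ and $\|f\|_{Y^l}=\sum_{|\alpha|\le l}\|\w{x}^\theta\p_x^\alpha f\|_1$.
\item $\om=\om_t(x)=\w{x/\w{t}}^{1/2}$.
\end{itemize}

\section{Divergence structures, extension and a good unknown}\label{s2}

We use the following standard facts (see \cite[Chapter III]{Galdi}). The kernel of $\QK$ consists of the divergence free $L^2$ fields which are tangent to $\p\cK$. Bogovskii's operator on $B_2$ is a right inverse of $\dive$ which maps the functions in $H_0^{l-1}(B_2)$ with zero integral boundedly into $H^l_0(B_2)$. Also, by elliptic regularity, for $l\ge1$,
\begin{equation}\label{divcurl}
\|X\|_{H^l(\cK)}\ls\|X\|_{L^2(\cK)}+\|(\dive X,\curl X)\|_{H^{l-1}(\cK)}\quad\text{if }X\cdot\nu|_{\p\cK}=0.
\end{equation}
Applying this to $F-\QK F$ shows that $\QK$ is bounded on $H^l(\cK)$.

\begin{lemma}[Divergence structures]\label{lem:div}
Let $U$ be a smooth solution of \eqref{EP} with data \eqref{data}, and set
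\begin{align*}
S&=(1+\rho)v\otimes v-E\otimes E+\big(p(1+\rho)-p(1)-\rho+\tfrac12|E|^2\big)\Id,\\
S'&=\big(h(\rho)-\rho+\tfrac12|v|^2\big)\Id-S.
\end{align*}
Then $v(t)$ is a gradient, and
\begin{gather}
\p_tE=-v-\QK(\rho v),\qquad \p_tv=E-\nabla\big(h(\rho)+\tfrac12|v|^2\big),\label{first}\\
(\Box+1)E=\QK\dive S,\qquad \p_t(\rho v)=\dive S'.\label{second}
\end{gather}
\end{lemma}

\begin{proof}
The quantity $\curl v/(1+\rho)$ is transported by the flow, so $\curl v=0$. This gives the second equation of \eqref{first}, and hence $v$ stays a gradient. The field $\p_tE+(1+\rho)v$ is divergence free and tangent, which gives the first.

Since $\curl E=0$, we have $\rho E=\dive(E\otimes E-\frac12|E|^2\Id)$, the classical formula for the Maxwell stress. The momentum balance therefore reads
\[
\p_t((1+\rho)v)=E-\nabla\rho-\dive S.
\]
Applying $\QK$ and using $\nabla\rho=\Delta E$, we get the first equation of \eqref{second}. Subtracting the equation for $\p_tv$ instead, we get the second.
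\end{proof}

Let $X=\nabla\psi$ on $\cK$, with $\int_{\cK_2}\psi=0$. Extend $\psi$ into $\cO$ by applying Stein's extension operator to $\psi|_{\cK_2}$, and let $\cX X$ be the gradient of the result. This is a gradient on $\R^2$ which equals $X$ on $\cK$, and $\|\cX X\|_{H^l(B_2)}\ls\|X\|_{H^l(\cK_2)}$ for all $l$.

\begin{lemma}\label{lem:ext}
There are linear operators $\cG,\cH$ such that, for vector fields $F\in H^1(\R^2)$ and gradients $X\in H^2(\cK)$,
\[
\cX\QK(F|_\cK)=\Q(F+\cG F),\qquad \cX\Delta X-\Delta\cX X=\nabla\cH X.
\]
The field $\cG F$ is supported in $\overline{B_2}$ and the function $\cH X$ in $\cO$. For $l\ge1$ and $2\le q<\infty$,
\begin{equation}\label{GH}
\|\cG F\|_{H^l}\ls\|F\|_{W^{l,q}(\R^2)},\qquad\|\cH X\|_{H^l}\ls\|X\|_{H^{l+2}(\cK_2)}.
\end{equation}
\end{lemma}

\begin{proof}
The field $\cX\Delta X-\Delta\cX X$ is a gradient which vanishes on the connected set $\cK$. Let $\cH X$ be its potential vanishing on $\cK$. The bound follows from Poincar\'e's inequality.

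The field $Z=\cX\QK F-F$ is divergence free on $\cK$ and tangent to $\p\cK$. So $\dive Z$ is supported in $\cO$ and has zero integral. Let $\cG F$ be its image under Bogovskii's operator. Then $\cX\QK F$ and $\Q(F+\cG F)$ are $L^2$ gradients with the same divergence, hence equal. Moreover
\[
\|\cG F\|_{H^l}\ls\|F\|_{H^l(B_2)}+\|\QK F\|_{H^l(\cK_2)}.
\]
Write $F-\Q F=\nabla^\perp\beta$ with $\int_{B_2}\beta=0$. The field $\nabla^\perp((1-\chi)\beta)$ lies in the kernel of $\QK$, so $\QK F=\Q F+\QK\nabla^\perp(\chi\beta)$ on $\cK$. Thus $\|\QK F\|_{H^l(\cK_2)}\ls\|(F,\Q F)\|_{H^l(B_2)}$. Since $\Q$ is bounded on $W^{l,q}$, \eqref{GH} follows.
\end{proof}

Put $u=\cX E$. From now on $v$ and $\rho$ also denote the extensions $\cX v$ and $\dive u$, and $S,S'$ are defined on $\R^2$ by the same formulas with $u$ in place of $E$. Lemmas \ref{lem:div} and \ref{lem:ext} give, on the whole plane,
\begin{gather}
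(\Box+1)u=\Q(\dive S+g)+\nabla k,\qquad g=\cG\dive S,\quad k=\cH E,\label{ueq}\\
v=-\p_tu-\Pi,\qquad \Pi=\Q\big(\rho v+\cG(\rho v)\big).\label{veq}
\end{gather}
Applying Lemma \ref{lem:ext} to extensions of $A$ and $-(1+\rho_0)v_0$, we also find
\begin{equation}\label{udata}
(u,\p_tu)(0)=(\Q\varphi_0,\Q\varphi_1),\qquad\|\w{x}^2(\varphi_0,\varphi_1)\|_{H^N}\ls\ve.
\end{equation}
The quadratic part of $S$ is
\[
S_2=\p_tu\otimes\p_tu-u\otimes u+\tfrac12\big(p''(1)(\dive u)^2+|u|^2\big)\Id.
\]
By \eqref{veq}, for a smooth function $\gamma$ with $\gamma(0)=0$,
\begin{equation}\label{S3}
S-S_2=\rho v\otimes v+\p_tu\otimes\Pi-\Pi\otimes v+\rho^2\gamma(\rho)\Id.
\end{equation}

Call a symbol $\sigma(\xi,\eta)$, possibly tensor valued, \emph{tempered} if it is smooth and each of its derivatives grows at most polynomially. Write
\[
T_\sigma(f_1,f_2)=(2\pi)^{-4}\iint e^{ix\cdot(\xi+\eta)}\sigma(\xi,\eta)\hat f_1(\xi)\hat f_2(\eta)\,d\xi d\eta.
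\]
Let $u_\pm=(\p_t\pm i\La)u$. Since $\p_tu=\re u_+$ and $u=\La^{-1}\im u_+$, we have $S_2=\sum_{\iota,\kappa=\pm}T_{\sigma^0_{\iota\kappa}}(u_\iota,u_\kappa)$ with tempered symbols $\sigma^0_{\iota\kappa}$. Following Shatah \cite{Shatah}, set
\begin{gather*}
\sigma_{\iota\kappa}=\frac{\sigma^0_{\iota\kappa}}{i(\iota\w{\xi}+\kappa\w{\eta}-\w{\xi+\eta})},\qquad
\cB=\sum_{\iota,\kappa}T_{\sigma_{\iota\kappa}}(u_\iota,u_\kappa),\\
\cD F=\sum_{\iota,\kappa}\big(T_{\sigma_{\iota\kappa}}(F,u_\kappa)+T_{\sigma_{\iota\kappa}}(u_\iota,F)\big).
\end{gather*}

\begin{lemma}[The good unknown]\label{lem:good}
The symbols $\sigma_{\iota\kappa}$ are tempered. With
\[
\cC=S-S_2-\cD\Q(\dive S+g),\qquad \cR=g-\dive\cD\nabla k,
\]
one has
\begin{equation}\label{NF}
\dive S+g=(\p_t-i\La)\dive\cB+\dive\cC+\cR.
\end{equation}
Hence $V=u_+-\Q\dive\cB$ solves
\begin{equation}\label{Veq}
(\p_t-i\La)V=\Q(\dive\cC+\cR)+\nabla k.
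\end{equation}
\end{lemma}

\begin{proof}
We have $(\w{\xi}+\w{\eta})^2-\w{\xi+\eta}^2\ge3$, and the same holds after permuting $\xi$, $\eta$, $-\xi-\eta$. So each denominator has modulus at least $c(\w{\xi}+\w{\eta})^{-1}$. Since $(\p_t\mp i\La)u_\pm=(\Box+1)u$, we get $(\p_t-i\La)\cB=S_2+\cD(\Box+1)u$. Now insert \eqref{ueq}.
\end{proof}

\section{Preliminaries}\label{s3}

Let $I$ be a time interval of length one, and let $\Omega=I\times\cK$. We recall the Gagliardo--Nirenberg and Moser inequalities
\begin{gather}
\|\p^af\|_{L^\infty(\Omega)}\ls\|f\|_{L^\infty(\Omega)}^{1-\vartheta}\|f\|_{H^N(\Omega)}^{\vartheta},\qquad\vartheta=\frac{|a|}{N-2}\le1,\label{GN}\\
\|\p^{a_1}f\cdots\p^{a_n}f\|_{L^2(\Omega)}\ls\|f\|_{L^\infty(\Omega)}^{n-1}\|f\|_{H^l(\Omega)},\qquad|a_1|+\dots+|a_n|\le l.\label{Moser}
\end{gather}
Set $\cE(t)=\sum_{|a|\le N}\|\p^aU(t)\|_{L^2(\cK)}$.

\begin{lemma}[Local existence]\label{lem:lwp}
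Let $N\ge8$, and let $U(0)\in H^N(\cK)$ be compatible up to order $N-1$, with $|\rho_0|\le1/2$. Then \eqref{EP} has a unique solution in $\bigcap_{j\le N}C^j([0,T],H^{N-j}(\cK))$, where $T$ is bounded below in terms of $\|U(0)\|_{H^N}$. If this norm is small, one can take $T=1$, and $\cE(t)\ls\|U(0)\|_{H^N}$ on $[0,1]$.
\end{lemma}

\begin{proof}
For the compressible Euler equations with the slip condition and a given force $E\in H^N((0,T)\times\cK)$, this is the classical local theory \cite{BdV,Schochet,Secchi}. It carries over from bounded to exterior domains by finite speed of propagation. Now consider the map $E\mapsto E(0)-\int_0^t\QK((1+\rho)v)ds$ on the forces in the unit ball of $H^N((0,T)\times\cK)$ which have the prescribed values $\p_t^jE(0)$, $j<N$. Since $\QK$ is bounded on each $H^l(\cK)$, the image has norm $O(T^{1/2})$. By the $L^2$ estimate for differences of solutions, the map is a contraction in $L^2$ for small $T$. Its fixed point satisfies $\dive E=\rho$ and solves \eqref{EP}. For small data, a fixed number of such steps reaches $t=1$.
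\end{proof}

\begin{lemma}\label{lem:weight}
The following operators are bounded in each of the norms $\|\om_t^{\pm1}f\|_2$, uniformly in $t\ge0$: the Fourier multipliers which are homogeneous of degree zero and smooth away from the origin, and $e^{is\La}$ for $|s|\le t$.
\end{lemma}

\begin{proof}
The weights $\om_t^{\pm2}$ are dilates of the $A_2$ weights $\w{x}^{\pm1}$. This proves the first assertion \cite[Chapter V]{Stein}. The identity
\begin{equation}\label{xcomm}
x_je^{-is\La}=e^{-is\La}(x_j-is\p_j\La^{-1})
\end{equation}
shows that $e^{is\La}$ is bounded in the norm $\|\om_t^2f\|_2$. The second assertion follows by interpolation and duality.
\end{proof}

\section{Pointwise estimates of the Cauchy problem}\label{s4}

\begin{lemma}\label{lem:disp}
There is an integer $m_0$ such that
\begin{align}
\|e^{it\La}f\|_\infty+\|e^{it\La}\Q f\|_\infty&\ls\w{t}^{-1}\|f\|_{W^{m_0,1}},\label{disp1}\\
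\|\nabla e^{it\La}\Q f\|_{L^\infty(B_2)}&\ls\w{t}^{-1-\theta}\|f\|_{Y^{m_0}}.\label{disp2}
\end{align}
Moreover, for every interval $J$,
\begin{equation}\label{TT}
\Big\|\int_Je^{-is\La}H(s)ds\Big\|_2^2\ls\iint_{J^2}\frac{\|H(s)\|_{W^{m_0,1}}\|H(s')\|_{1}}{\w{s-s'}}\,dsds'.
\end{equation}
\end{lemma}

\begin{proof}
Let $q(\xi)$ be homogeneous of degree $d\in\{0,1\}$ and smooth away from the origin. Let $K_j(t,x)$, $j\le0$, be the kernel of $e^{it\La}\La^{-m_0}q(-i\nabla)P_j$, with $m_0$ large and even. We may assume $t\ge0$. Then
\[
|K_j(t,x)|\ls2^{(2+d)j}(1+4^jt)^{-1}.
\]
The exponent $-1$ can be replaced by $-2$ if $|x|\ll2^jt$, and also if $j<0$ and $|x|\gg2^jt$. For $j<0$, these are the stationary and nonstationary phase estimates after the substitution $\xi=2^j\eta$. Indeed, on $|\eta|\approx1$ the functions $4^{-j}(\w{2^j\eta}-1)$ are bounded in $C^\infty$, and their gradients and Hessian determinants have size one. For $j=0$, one applies the same estimates to each dyadic piece, and $\La^{-m_0}$ absorbs the polynomial growth of the constants.

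For given $(t,x)$, the improved bound fails for only $O(1)$ indices $j$, and these satisfy $2^j\ls\min\{1,|x|/t\}$. Therefore $\sum_j|K_j|\ls1$, and for $t\ge1$,
\[
\sum_{j\le0}|K_j(t,x)|\ls t^{-1-d/2}+t^{-1}\min\{1,|x|/t\}^d\ls t^{-1-d\theta}\w{x}^{d\theta}.
\]
This proves \eqref{disp1} and \eqref{disp2}. Expanding the square and using \eqref{disp1} gives \eqref{TT}.
\end{proof}

We shall often use the elementary bounds
\begin{equation}\label{conv}
\int_0^t\w{t-s}^{-\mu}\w{s}^{-\mu'}ds\ls\w{t}^{-\min\{\mu,\mu'\}}\qquad\text{if }\mu,\mu'\ge0,\ \max\{\mu,\mu'\}>1.
\end{equation}
The next two lemmas deal with the excluded case $\mu=\mu'=1$.

\begin{lemma}[Gradient sources at the plasma frequency]\label{lem:loc}
Suppose that for $0\le s\le t$,
\[
\w{s}\|(k,\p_sk)(s)\|_{W^{m_0+2,1}}+\w{s}^{1+\theta}\|(\p_s^2+1)k(s)\|_{W^{m_0+2,1}}\le1.
\]
Then $\big\|\int_0^te^{i(t-s)\La}\nabla k(s)ds\big\|_\infty\ls\w{t}^{-1}$.
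\end{lemma}

\begin{proof}
Fix $j\le0$ and put $s_j=\min\{t,2^{-4j/\theta}\}$. By \eqref{disp1},
\[
\Big\|\int_0^{s_j}e^{i(t-s)\La}\nabla P_jk\,ds\Big\|_\infty
\ls2^j\int_0^{s_j}\frac{ds}{\w{t-s}\w{s}}\ls\frac{2^j\ln(2+s_j)}{\w{t}}\ls\frac{2^j(1+|j|)}{\w{t}}.
\]
Suppose $s_j<t$, and put $W_j(s)=e^{i(t-s)\La}\nabla\Delta^{-1}P_j$. Then $(\p_s^2+1)W_j=e^{i(t-s)\La}\nabla P_j$, so two integrations by parts give
\begin{equation}\label{ibp}
\int_{s_j}^te^{i(t-s)\La}\nabla P_jk\,ds=-\Big[W_j(\p_sk+i\La k)\Big]_{s_j}^t+\int_{s_j}^tW_j(\p_s^2+1)k\,ds.
\end{equation}
By \eqref{disp1} and by the size of the Fourier support,
\[
\|W_j(s)f\|_\infty\ls\min\{2^{-j}\w{t-s}^{-1},2^j\}\|f\|_{W^{m_0,1}}.
\]
A boundary term at a time $s\ge t/2$ is thus $O(2^j\w{t}^{-1})$. If $s_j<t/2$, the boundary term at $s_j$ is $O(2^{-j}s_j^{-1}\w{t}^{-1})$, which is also $O(2^j\w{t}^{-1})$. By \eqref{conv}, the last integral in \eqref{ibp} is bounded by
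\[
C2^{-j}s_j^{-\theta/2}\int_0^t\w{t-s}^{-1}\w{s}^{-1-\theta/2}ds\ls2^j\w{t}^{-1}.
\]
Summing over $j\le0$ finishes the proof.
\end{proof}

\begin{lemma}[Sources with one controlled boost]\label{lem:cubic}
Let $\delta_0=1/100$. Suppose that for $|\alpha|\le m_0$ and $0\le s\le t$,
\[
\w{s}\|\om_s^2\p_x^\alpha F(s)\|_1+\w{s}^2\|\p_x^\alpha F(s)\|_2+\w{s}^{3/2}\|\om_s^{-1}L\p_x^\alpha F(s)\|_2\le\w{s}^{\delta_0}.
\]
Then $\Psi=\int_0^te^{i(t-s)\La}\Q F(s)ds$ satisfies
\[
\|\Psi\|_\infty\ls\w{t}^{-1},\qquad\|\nabla\Psi\|_{L^\infty(B_2)}\ls\w{t}^{-1-\theta}.
\]
\end{lemma}

\begin{proof}
For $T=1,2,4,\dots$, let $J_T=\{s\in[0,t]:T\le1+s<2T\}$, $r=T^{4/3}$ and $F_T=\chi(x/r)F$. For $s\in J_T$ and $|x|\ge r$ we have $\w{x}^\theta\om_s^{-2}\ls Tr^{\theta-1}=T^{-4/15}$. Hence
\[
\|(F-F_T)(s)\|_{Y^{m_0}}\ls\w{s}^{-5/4}.
\]
By Lemma \ref{lem:disp} and \eqref{conv}, the total contribution of these terms obeys both estimates.

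The rest of $\Psi$ is $\sum_Te^{it\La}\Q f_T$, where $f_T=\int_{J_T}e^{-is\La}F_Tds$. By Lemma \ref{lem:disp}, it suffices to prove
\begin{equation}\label{profile}
\|f_T\|_{Y^{m_0}}\ls T^{-1/10}.
\end{equation}
Fix $|\alpha|\le m_0$ and write $H=\p_x^\alpha F_T$, $f=\p_x^\alpha f_T$. On the support of $H$ we have $\om_s\ls T^{1/6}$, and a boost falling on the cutoff gives a factor $O(T/r)$. Thus
\[
\|H\|_2\ls T^{-2+\delta_0},\qquad\|LH\|_2\ls T^{-4/3+\delta_0}.
\]
From \eqref{xcomm} we get the familiar relation between boosts and weights (cf. \cite{HN}),
\[
i\La x_je^{-is\La}H=e^{-is\La}L_jH-\p_s\big(e^{-is\La}x_jH\big).
\]
Integrating over $J_T$ yields $\|\w{x}f\|_2\ls T^{-1/3+\delta_0}+rT^{-2+\delta_0}\ls T^{-1/3+\delta_0}$. Using \eqref{xcomm} twice gives the crude bound $\|\w{x}^2f\|_2\ls r^2T^{-1+\delta_0}=T^{5/3+\delta_0}$. By H\"older's inequality,
\[
\|\w{x}^\theta f\|_1\ls\|\w{x}^{1+2\theta}f\|_2\le\|\w{x}f\|_2^{1-2\theta}\|\w{x}^2f\|_2^{2\theta}\ls T^{-1/3+4\theta+\delta_0}.
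\]
This proves \eqref{profile}.
\end{proof}

\section{Local decay estimates of the initial boundary value problem}\label{s5}

The following lemma is proved by the Fourier--Laplace method of Vainberg \cite{Vainberg}. It concerns $\nabla\zeta$ and not $\zeta$, which is why the kernel is integrable.

\begin{lemma}\label{lem:Neu}
Assume \eqref{res}. For each $l\ge1$ there is $l'=l'(l,M)$ with the following property. Let $\zeta$ be a sufficiently smooth function on $(-\infty,T]\times\overline\cK$ which has bounded support and vanishes for $t\le0$. Suppose that $(\Box+1)\zeta=0$, and set $b=\p_\nu\zeta|_{\p\cK}$. Then
\begin{equation}\label{Neu}
\|\nabla\zeta(t)\|_{H^l(\cK_2)}\ls\int_0^t\w{t-s}^{-3/2}\|(1+\p_s)^{l'}b(s)\|_{H^{l+1}(\p\cK)}ds.
\end{equation}
\end{lemma}

\begin{proof}
For $\im\lambda>0$, let $\cN(\lambda)b\in H^2(\cK)$ be the solution of $(\Delta+\lambda^2)f=0$, $\p_\nu f=b$. We regard $\nabla\cN(\lambda)$ as an operator from $H^{l+1}(\p\cK)$ to $H^l(\cK_2)$.

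\emph{Step 1: frequencies away from zero.} Take $\chi_0=1$ on $B_3$. Put $\tilde R=\chi_0R\chi_0$ and $\tilde R_0=\chi_0R_0\chi_0$, where $R_0$ is the free resolvent. We use Vodev's identity \cite{Vodev}:
\begin{multline*}
\tilde R(\lambda)-\tilde R(\mu)=(\lambda^2-\mu^2)\tilde R(\lambda)\chi(2-\chi)\tilde R(\mu)\\
+\big(1-\chi-\tilde R(\lambda)[\Delta,\chi]\big)\big(\tilde R_0(\lambda)-\tilde R_0(\mu)\big)\big(1-\chi+[\Delta,\chi]\tilde R(\mu)\big).
\end{multline*}
It follows by continuation from the resolvent identity and the relations $(1-\chi)R=R_0(1-\chi+[\Delta,\chi]R)$ and $R(1-\chi)=(1-\chi-R[\Delta,\chi])R_0$.

Let $\mu$ be real, $|\mu|\ge1$ and $|\lambda-\mu|\le1/2$. Then $\|\tilde R_0(\lambda)-\tilde R_0(\mu)\|_{L^2\to H^1}\ls|\lambda-\mu|$, and $\|[\Delta,\chi]\tilde R(\mu)\|\ls|\mu|^{M+1}$ by \eqref{res} and elliptic regularity. Hence, if $\lambda$ is not a pole,
\[
\|\tilde R(\lambda)\|\ls|\mu|^M+|\lambda-\mu||\mu|^{M+1}(1+\|\tilde R(\lambda)\|).
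\]
So $\tilde R$ is holomorphic and $O(|\mu|^M)$ on the disc $|\lambda-\mu|\le c|\mu|^{-M-1}$. At the remaining large $\lambda$ in the upper half plane, it is polynomially bounded by the spectral theorem.

We have $\cN(\lambda)b=\beta+R(\lambda)(\Delta+\lambda^2)\beta$, where $\beta$ is a lifting of $b$ supported in $B_2$ with $\p_\nu\beta=b$. By elliptic regularity, $\nabla\cN(\lambda)$ extends holomorphically across $\R\setminus\{0\}$ and is polynomially bounded at infinity in $\im\lambda\ge0$. By Cauchy's estimates, its derivatives on $\R$ are polynomially bounded at infinity too.

\emph{Step 2: frequencies near zero.} Let $G_\lambda=\frac i4H_0^{(1)}(\lambda|x|)$ and $G_0=-\frac1{2\pi}\ln|x|$. For small $\lambda$ in the sector $-\pi/2<\arg\lambda<3\pi/2$, the expansion of the Hankel function gives
\begin{equation}\label{Hankel}
|\nabla G_\lambda(x)-\nabla G_0(x)|\ls|\lambda|^2\big|\ln|\lambda|\big|\quad\text{for bounded }x.
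\end{equation}
Let $\cS_\lambda\varphi$ be the single layer potential with kernel $G_\lambda$, and let $\Gamma_\lambda\varphi$ be its normal derivative from the side of $\cK$. On $L^2(\p\cK)$, the operator $\Gamma_0+\frac12$ is compact.

We claim that $\Gamma_0$ is injective. If $\Gamma_0\varphi=0$, then $\cS_0\varphi$ has zero flux at infinity, so $\int\varphi=0$ and $\cS_0\varphi=O(|x|^{-1})$. Green's formula gives $\cS_0\varphi=0$ on $\cK$. The maximum principle gives $\cS_0\varphi=0$ on $\cO$, and then $\varphi=0$ by the jump relation.

Thus $\Gamma_0$ is invertible. By \eqref{Hankel}, so is $\Gamma_\lambda$ for small $\lambda$, and $\cN(\lambda)=\cS_\lambda\Gamma_\lambda^{-1}$ is holomorphic in the sector. Put $\cM_0=\nabla\cS_0\Gamma_0^{-1}$ and $X=\nabla\cN(\lambda)b-\cM_0b$, where $\|b\|_{H^{l+1}}=1$. By \eqref{Hankel}, $\|X\|_{L^2(\cK_3)}\ls|\lambda|$. The field $X$ is curl free and tangent, and $\dive X=-\lambda^2\cN(\lambda)b$. Also $\|\cN(\lambda)b\|_{H^l(\cK_3)}\ls|\ln|\lambda||$, by the size of $G_\lambda$ and elliptic regularity. The localized form of \eqref{divcurl} now gives
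\begin{equation}\label{low}
\|\nabla\cN(\lambda)-\cM_0\|\ls|\lambda|\quad\text{for small $\lambda$ in the sector.}
\end{equation}

\emph{Step 3: the kernel.} Let $\cM(\tau)=\nabla\cN(\sqrt{\tau^2-1})$, where the root maps the upper half plane into itself. This function is holomorphic for $\im\tau>0$, and continuous and polynomially bounded for $\im\tau\ge0$. On $\R\setminus\{\pm1\}$ it is smooth, and its derivatives are polynomially bounded at infinity. By \eqref{low} and Cauchy's estimates, near $\pm1$,
\[
\|\p_\tau^n(\cM(\tau)-\cM_0)\|\ls|\tau\mp1|^{1/2-n},\qquad n\le2.
\]
For large $l'$ set
\[
K(t)=\frac1{2\pi}\int_\R e^{-it\tau}(1-i\tau)^{-l'}\cM(\tau)d\tau.
\]
By the Paley--Wiener theorem, $K(t)=0$ for $t<0$. After two integrations by parts, the dyadic piece $|\tau\mp1|\approx2^j$ of $\cM-\cM_0$ contributes $O(2^{3j/2}(1+2^jt)^{-2})$, and the remaining smooth part contributes $O(\w{t}^{-2})$. Hence $\|K(t)\|\ls\w{t}^{-3/2}$.

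Extend $b$ beyond time $T$ with compact support, and extend $\zeta$ by solving the Neumann problem. The Fourier--Laplace transform in $t$ gives $\nabla\hat\zeta(\tau)=\cM(\tau)\hat b(\tau)$ for $\im\tau>0$. That is, $\nabla\zeta=K*(1+\p_t)^{l'}b$, which proves \eqref{Neu}.
\end{proof}

\section{Energy estimates}\label{s6}

\subsection{Bootstrap assumption}

Let the hypotheses of Theorem \ref{thm} hold, and let $U$ be the solution on $[0,T_*]$, where $T_*\ge1$. In this section and the next we assume
\begin{equation}\label{BA}
\sum_{|a|\le1}\|\p^aU(t)\|_{L^\infty(\cK)}\le\ve_1\w{t}^{-1},\qquad0\le t\le T_*,
\end{equation}
with $\ve\le\ve_1\ll1$. Constants may depend on $N$, but never on $T_*$, $\ve$ or $\ve_1$.

We write $X\la Y$ when the following holds: for every $\delta>0$, one has $X\le C\w{t}^\delta Y$ on $[0,T_*]$, provided that $N$ is large in terms of $\delta$ and of the number of derivatives in $X$, and that $\ve_1$ is then small enough. A statement ``for every $a$'' is read in the same way, with $N$ large in terms of $a$. For given $m$, only finitely many such statements enter the proof of the theorem, so one value of $N_0$ serves for all of them.

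\subsection{Energy estimates}

\begin{lemma}\label{lem:energy}
Under \eqref{BA}, $\cE(t)\ls\ve\w{t}^{C\ve_1}$.
\end{lemma}

\begin{proof}
Write $\rho^j=\p_t^j\rho$, $v^j=\p_t^jv$ and $E^j=\p_t^jE$ in this proof. Set
\begin{align*}
e_0&=\int_\cK\Big(\tfrac12(1+\rho)|v|^2+\int_0^\rho h(s)ds+\tfrac12|E|^2\Big)dx,\\
e_j&=\frac12\int_\cK\big(h'(\rho)|\rho^j|^2+2\rho^jv\cdot v^j+(1+\rho)|v^j|^2+|E^j|^2\big)dx,\quad1\le j\le N.
\end{align*}
Then $e=\sum_{j\le N}e_j\approx\sum_{j\le N}\|\p_t^jU\|_{L^2(\cK)}^2$. The physical energy $e_0$ is conserved, by \eqref{first}.

We first recover the space derivatives. With $n_1=h(\rho)-\rho+\frac12|v|^2$ and $n_2=\rho v$, the equations give
\[
\nabla\rho=E-\p_tv-\nabla n_1,\qquad\dive v=-\p_t\rho-\dive n_2,\qquad\dive E=\rho.
\]
The fields $v^j$ and $E^j$ are curl free and tangent. By \eqref{divcurl} and induction on the number of space derivatives,
\begin{equation}\label{ell}
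\cE(t)\ls e(t)^{1/2}+\sum_{|a|\le N}\|\p^a(n_1,n_2)(t)\|_{L^2(\cK)}.
\end{equation}
Let $I=[t-1,t]\subset[0,T_*]$ and $\Omega=I\times\cK$. Taking the $L^2(I)$ norm of \eqref{ell} and absorbing the last term by \eqref{Moser}, we get
\begin{equation}\label{slab}
\|U\|_{H^N(\Omega)}^2\ls\sup_Ie.
\end{equation}

For $j\ge1$ put $J_j=(1+\rho)v^j+\rho^jv$ and $\mu_j=h'(\rho)\rho^j+v\cdot v^j$. Differentiating the equations in time gives
\[
\p_t\rho^j=-\dive(J_j+Z_j),\qquad\p_tv^j=E^j-\nabla(\mu_j+z_j),\qquad\p_tE^j=-\QK(J_j+Z_j).
\]
Here $Z_j$, $\nabla Z_j$ and $\nabla z_j$ are sums, with bounded coefficients, of products of at least two derivatives of $U$. Each of these derivatives has positive order, and the total order is at most $N+1$. Applying \eqref{Moser} to $\p U$, we get
\[
\|(Z_j,\nabla Z_j,\nabla z_j)\|_{L^2(\Omega)}\ls\ve_1t^{-1}\|U\|_{H^N(\Omega)}.
\]
Since $J_j\cdot\nu=0$ and $\QK E^j=E^j$,
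\[
\frac{de_j}{dt}=-\int_\cK\big(\mu_j\dive Z_j+J_j\cdot\nabla z_j+E^j\cdot Z_j\big)dx+O(\|\p_tU\|_{L^\infty}e_j).
\]
For $j=N$, this identity is justified by mollifying in $t$, which preserves the boundary condition, and using Friedrichs' lemma.

Together with \eqref{slab}, this yields $\sup_Ie\le e(t-1)+C\ve_1t^{-1}\sup_Ie$. By iteration and Lemma \ref{lem:lwp}, $e(t)\ls\ve^2\w{t}^{C\ve_1}$. Finally, \eqref{GN}, \eqref{BA} and \eqref{slab} give $\|\p^aU\|_{L^\infty}\ls\ve_1$ for $|a|\le N/2$. So the last term of \eqref{ell} is $O(\ve_1\cE(t))$ at each time, and the lemma follows.
\end{proof}

By \eqref{GN}, \eqref{BA} and the boundedness of $\cX$, we obtain for every $a$ and $2\le q\le\infty$,
\begin{equation}\label{rough}
\|\p^a(u,v)\|_q\la\ve_1\w{t}^{-1+2/q}.
\end{equation}

\subsection{Weighted estimates and the estimate of one boost}

For $n\ge1$, we introduce three classes of functions on $[0,T_*]\times\R^2$. Each bound is required for every $a$.
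\begin{align*}
f\in\cA_n:&\quad\w{t}\|\p^af\|_\infty+\|\om\p^af\|_2\la\ve_1^n\w{t}^{1-n};\\
f\in\cA_n^*:&\quad f\in\cA_n\ \text{ and }\ \|\om^{-1}L\p^af\|_2\la\ve_1^n\w{t}^{3/2-n};\\
f\in\cA_n^c:&\quad\|\w{x}^2\p^af\|_2\la\ve_1^n\w{t}^{-n}.
\end{align*}
Thus $\cA_n^*$ gains a factor $\w{t}^{1/2}$ over the trivial bound
\begin{equation}\label{trivial}
\|\om^{-1}Lf\|_2\ls\w{t}\|\om\p f\|_2.
\end{equation}

\begin{lemma}\label{lem:rules}
{\rm(i)} The three classes are stable under $\p$ and $\La^{\pm1}$. An element of $\cA_n$ supported in $\overline{B_2}$ lies in $\cA_n^c$. Moreover
\[
\Q\cA_n\subset\cA_n,\qquad\cG\cA_n\subset\cA_n^c,\qquad\Q\cA_n^c\subset\cA_n^*.
\]

{\rm(ii)} Let $\sigma$ be tempered, $f_1\in\cA_n$, $f_2\in\cA_{n'}$ and $f=T_\sigma(f_1,f_2)$. Then $f\in\cA_{n+n'}$ and
\begin{equation}\label{L1}
\|\om^2\p^af\|_1\la\ve_1^{n+n'}\w{t}^{2-n-n'}.
\end{equation}
If both factors lie in the classes $\cA^*$, so does $f$. If one factor lies in a class $\cA^c$, so does $f$.

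{\rm(iii)} Suppose that $f\in\cA_n^*$ and $\p_tf=\dive F+f'$, where $F\in\cA_n$ and $f'\in\cA_n^c$. Then $\Q f\in\cA_n^*$.
\end{lemma}

\begin{proof}
Translations satisfy
\begin{equation}\label{transl}
\om^{\pm1}(x)\ls\w{y}^{1/2}\om^{\pm1}(x-y),\qquad L_j[f(t,x-y)]=(L_jf+y_j\p_tf)(t,x-y).
\end{equation}

(i) The kernel of $\La^{-1}$ is integrable against every power of $\w{y}$, and $\La=\La^{-1}(1-\Delta)$. With \eqref{transl}, this proves the first assertion. The second is clear. For $f\in\cA_n$ and $2<q<\infty$, we have $\|\p^af\|_{W^{l,q}}\la\ve_1^n\w{t}^{-n+2/q}$. Since $q$ is arbitrary, the first two inclusions follow from $\|\Q f\|_\infty\ls\|f\|_{W^{1,q}}$, Lemma \ref{lem:weight} and \eqref{GH}. The third follows from the first, Lemma \ref{lem:weight} and \eqref{trivial}.

(ii) For large $l$, the symbol $\sigma\w{\xi}^{-2l}\w{\eta}^{-2l}$ has a kernel $K(y,z)=O((1+|y|+|z|)^{-10})$, and
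\[
f(x)=\iint K(y,z)\,(\La^{2l}f_1)(x-y)\,(\La^{2l}f_2)(x-z)\,dydz.
\]
All the claims follow from \eqref{transl}, the Leibniz rule and H\"older's inequality. For \eqref{L1}, put both factors in $L^2$. For the $L^2$ bounds, put the factor which carries the weight or the boost in $L^2$, and the other in $L^\infty$.

(iii) We have
\[
L_j\Q f=\Q L_jf+[x_j,\Q]\dive F+[x_j,\Q]f'.
\]
The multiplier $[x_j,\Q]\dive$ is homogeneous of degree zero. Lemma \ref{lem:weight} and the bound $|x|\ls\w{t}\om^2$ therefore give
\[
\|\om^{-1}L\Q f\|_2\ls\|\om^{-1}Lf\|_2+\|F\|_2+\w{t}\|\om f'\|_2\la\ve_1^n\w{t}^{3/2-n}.
\]
The same argument applies to $\p^af$.
\end{proof}

\begin{lemma}\label{lem:A1}
Under \eqref{BA}, $u,v\in\cA_1$.
\end{lemma}

\begin{proof}
In view of \eqref{rough}, only the weighted bound is needed. Fix $t_0\le T_*$ and $r\ge1$, and let $\varpi=\min\{\om_{t_0}^{3/2},r\}$. Then $|\nabla\varpi|\le\w{t_0}^{-1}\varpi$. The weight $\varpi^{-2}$ is the maximum of two $A_1$ weights, so $\varpi^2\in A_2$, uniformly in $t_0$ and $r$. In particular $\Q$ is bounded in the norm $\|\varpi f\|_2$.

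Let $y(t)=\|\varpi(u,\p u)(t)\|_2$, which is finite. By \eqref{udata}, $y(0)\ls\ve$. By \eqref{veq}, \eqref{GH} and \eqref{rough}, $\|\varpi v\|_2\ls y+\ve_1$. On $\cK$ we have $|\dive S|\ls|U||\nabla U|\ls\ve_1\w{t}^{-1}|U|$. The localized terms in \eqref{ueq} satisfy
\[
\|\dive S\|_{L^2(\cO)}+\|g\|_2+\|\nabla k\|_2\la\ve_1\w{t}^{-1}.
\]
Multiplying \eqref{ueq} by $\varpi^2\p_tu$ and integrating, we thus get
\[
y'\ls\big(\w{t_0}^{-1}+\ve_1\w{t}^{-1}\big)y+\ve_1\w{t}^{\delta-1},\qquad t\le t_0.
\]
Apply Gronwall's inequality and let $r\to\infty$. This gives $\|\om^{3/2}(u,v)\|_2\la\ve_1$.

On each unit cube $D\subset[0,T_*]\times\R^2$ and for $N\ge3|a|+6$,
\[
\|\p^af\|_{L^\infty(D)}\ls\|f\|_{L^2(D)}^{2/3}\|f\|_{H^N(D)}^{1/3}.
\]
Let $I\subset[0,T_*]$ be a unit interval containing $t$. Multiplying by $\om$, summing the squares over the cubes in $I\times\R^2$ and using H\"older's inequality, we find
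\[
\|\om\p^af(t)\|_2\ls\|\om^{3/2}f\|_{L^2(I\times\R^2)}^{2/3}\|f\|_{H^N(I\times\R^2)}^{1/3}.
\]
Take $f=(u,v)$ and use Lemma \ref{lem:energy}.
\end{proof}

\begin{lemma}\label{lem:boost}
Under \eqref{BA},
\[
\cB,\ \Pi,\ \Q(\dive S+g)\in\cA_2,\qquad\cR\in\cA_2^c,\qquad\cC\in\cA_3^*,
\]
and $\|\om^2\p^a\cC\|_1\la\ve_1^3\w{t}^{-1}$ for every $a$.
\end{lemma}

\begin{proof}
By the chain rule, composition with a smooth function vanishing at zero preserves $\cA_1$ and $\cA_1^*$. Lemmas \ref{lem:rules} and \ref{lem:A1}, with \eqref{GH} and \eqref{S3}, give successively
\[
S,S',\cB,\Pi\in\cA_2,\qquad k\in\cA_1^c,\qquad g,\cR\in\cA_2^c,\qquad\cC\in\cA_3.
\]
They also give the $L^1$ bound. It remains to estimate the boosts of $\cC$.

We first show that $u\in\cA_1^*$. Put $F=\Q(\dive\cC+\cR)$, so that
\begin{equation}\label{Fbound}
\|\om\p^aF\|_2\la\ve_1^2\w{t}^{-2}.
\end{equation}
Since $[\La,x_j]=-\p_j\La^{-1}$, equation \eqref{Veq} implies
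\[
(\p_t-i\La)L_j\p^aV=(L_j+i\p_j\La^{-1})\p^a(F+\nabla k).
\]
For $0\le s\le t$ we have $(s+|x|)\om_t^{-1}\ls\w{t}^{1/2}\w{s}^{1/2}\om_s$. Duhamel's formula and Lemma \ref{lem:weight} therefore give
\begin{align*}
\|\om_t^{-1}L\p^aV(t)\|_2\ls{}&\w{t}^{1/2}\Big(\|\om_0\p\p^aV(0)\|_2+\int_0^t\w{s}^{1/2}\|\om_s\p\p^aF\|_2ds\Big)\\
&+\int_0^t\|\p^a(F+\nabla k)\|_2ds+\Big\|\int_0^te^{-is\La}L\p^a\nabla k\,ds\Big\|_2.
\end{align*}
By \eqref{Fbound} and $V\in\cA_1$, the first line is $\ls\ve_1\w{t}^{1/2}$, and the next integral is $\la\ve_1$. Since $k$ is supported in $\cO$, we have $\|L\p^a\nabla k\|_{W^{m_0,1}}\la\ve_1$. By \eqref{TT}, the last term is then $\la\ve_1\w{t}^{1/2}$. Moreover $\|\om^{-1}L\p^a\Q\dive\cB\|_2\la\ve_1^2$ by \eqref{trivial}. Hence $u_+\in\cA_1^*$, and so $u,\rho\in\cA_1^*$. Applying \eqref{trivial} to $\Pi\in\cA_2$ in \eqref{veq}, we get $v\in\cA_1^*$ as well.

It follows that $S,\rho v\in\cA_2^*$. Now we use the two divergence structures:
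\[
\p_t\dive S=\dive\p_tS,\qquad\p_t(\rho v)=\dive S'+f'.
\]
Here $f'\in\cA_2$ is supported in $\cO$ by \eqref{second}, so $f'\in\cA_2^c$. Lemma \ref{lem:rules}(iii) gives $\Q\dive S,\ \Q(\rho v)\in\cA_2^*$. By Lemma \ref{lem:rules}(i), the same is true of $\Q g$ and $\Q\cG(\rho v)$. Thus $\Pi$ and $\Q(\dive S+g)$ belong to $\cA_2^*$. By \eqref{S3}, $\cC$ is a finite sum of terms $T_\sigma(f_1,f_2)$ with $f_1\in\cA_1^*$ and $f_2\in\cA_2^*$. Hence $\cC\in\cA_3^*$.
\end{proof}

\section{Improved pointwise estimates and proof of Theorem \ref{thm}}\label{s7}

Put $\ve_2=\ve+\ve_1^2$. According to \eqref{ueq}, we split $u=w+\nabla\zeta$, where, on $[0,T_*]\times\R^2$,
\begin{align}
(\Box+1)w&=\Q(\dive S+g),&(w,\p_tw)(0)&=(\Q\varphi_0,\Q\varphi_1),\label{weq}\\
(\Box+1)\zeta&=k,&(\zeta,\p_t\zeta)(0)&=(0,0).\label{zeq}
\end{align}

\subsection{Decay of the incident field}

\begin{lemma}\label{lem:w}
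Under \eqref{BA}, for every $a$,
\[
\|\p^aw\|_\infty\ls\ve_2\w{t}^{-1},\qquad\|\p^a(\p_t^2+1)w\|_{L^\infty(B_2)}\ls\ve_2\w{t}^{-1-\theta}.
\]
\end{lemma}

\begin{proof}
By \eqref{NF}, the function $w_+=(\p_t+i\La)w$ is given by
\begin{align*}
w_+(t)={}&\Q\dive\cB(t)+e^{it\La}\Q\big(\varphi_1+i\La\varphi_0-\dive\cB(0)\big)\\
&+\int_0^te^{i(t-s)\La}\Q\cR\,ds+\int_0^te^{i(t-s)\La}\Q\dive\cC\,ds.
\end{align*}
We claim that for every $\alpha$ and for $n=0,1$,
\begin{equation}\label{wplus}
\w{t}\|\p_x^\alpha\La^{-n}w_+\|_\infty+\w{t}^{1+\theta}\|\nabla\p_x^\alpha\La^{-n}w_+\|_{L^\infty(B_2)}\ls\ve_2.
\end{equation}
The first term of $w_+$ lies in $\cA_2$, so it obeys this bound. In the second, the expression in parentheses has $Y^l$ norm $O(\ve_2)$, by \eqref{udata} and \eqref{L1}, and Lemma \ref{lem:disp} applies. In the third, $\|\cR\|_{Y^l}\la\ve_1^2\w{t}^{-2}$, and we use Lemma \ref{lem:disp} with \eqref{conv}. In the fourth, Lemma \ref{lem:boost} shows that $c\,\ve_1^{-3}\p_x^\alpha\La^{-n}\dive\cC$ satisfies the hypotheses of Lemma \ref{lem:cubic} for some $c>0$. This proves \eqref{wplus}.

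Since $w=\La^{-1}\im w_+$ and $\p_tw=\re w_+$, we obtain
\[
\w{t}\|\p^aw\|_\infty+\w{t}^{1+\theta}\|\nabla\p^aw\|_{L^\infty(B_2)}\ls\ve_2
\]
when $\p^a$ contains at most one time derivative. Now $(\p_t^2+1)w=\Delta w+\Q(\dive S+g)$, and the last term lies in $\cA_2$. By induction, this equation extends the bound to every $a$. It then gives the second estimate of the lemma.
\end{proof}

\subsection{Decay of the reflected field}

\begin{lemma}[Improvement of \eqref{BA}]\label{lem:impr}
Under \eqref{BA}, for every $a$,
\[
\|\p^aU\|_{L^\infty(\cK)}+\|\p^ak\|_2\ls\ve_2\w{t}^{-1}.
\]
\end{lemma}

\begin{proof}
Since $k$ is supported in $\cO$, we have $(\Box+1)\zeta=0$ on $\cK$. Hence the time derivatives of $\zeta$ vanish on $\cK$ at $t=0$, and $\zeta|_\cK$ extends by zero to $t<0$ without loss of smoothness. Its support is bounded, by finite speed of propagation. The condition $E\cdot\nu=0$ reads $\p_\nu\zeta=-w\cdot\nu$.

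Apply Lemma \ref{lem:Neu} to $\p_t^j\zeta$ and to $\p_t^j(\p_t^2+1)\zeta$. Using Lemma \ref{lem:w}, \eqref{conv} and $E=w+\nabla\zeta$, we get for all $j$ and $l$,
\[
\w{t}\|\p_t^jE\|_{H^l(\cK_2)}+\w{t}^{1+\theta}\|\p_t^j(\p_t^2+1)E\|_{H^l(\cK_2)}\ls\ve_2.
\]
The operator $\cH$ does not depend on time. By \eqref{GH}, the function $k=\cH E$ satisfies the same bounds in $H^l(\R^2)$, and hence in $W^{l,1}(\R^2)$.

We can now apply Lemma \ref{lem:loc} to $\p_x^\alpha k$. By \eqref{zeq}, it gives
\[
\|\p_x^\alpha(\p_t+i\La)\nabla\zeta\|_\infty\ls\ve_2\w{t}^{-1}.
\]
Since $\La^{-1}$ is bounded on $L^\infty$, the same bound holds for $\p_x^\alpha\nabla\zeta$ and $\p_x^\alpha\p_t\nabla\zeta$. Equation \eqref{zeq} extends it to every $\p^a\nabla\zeta$. With Lemma \ref{lem:w}, we conclude that $\|\p^au\|_\infty\ls\ve_2\w{t}^{-1}$. Finally, $\rho=\dive u$ and $v=-\p_tu-\Pi$, where $\Pi\in\cA_2$.
\end{proof}

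\subsection{Proof of Theorem \ref{thm}}

\begin{proof}[Proof of Theorem \ref{thm}]
Choose $N_0$ so that, for $N\ge N_0$ and small $\ve_1$, Lemma \ref{lem:impr} holds for $|a|\le m+m_0+1$. We also require that \eqref{Fbound} and the bounds for $\cB$ hold with $\delta=1/4$ for $|a|\le m+1$. Then \eqref{BA} implies
\[
\sum_{|a|\le m}\|\p^aU(t)\|_{L^\infty(\cK)}\le C_*(\ve+\ve_1^2)\w{t}^{-1},\qquad0\le t\le T_*.
\]
Enlarging $C_*\ge1$, we may assume by Lemma \ref{lem:lwp} that the left side is at most $C_*\ve\w{t}^{-1}$ on $[0,1]$.

Take $\ve_1=4C_*\ve$, and take $\ve_0$ so small that $\ve_1^2\le\ve$ and that $\ve_1$ meets the smallness conditions above. Then \eqref{BA} holds on $[0,1]$. On any interval $[0,T_*]$ where it holds, it holds with $\ve_1/2$ in place of $\ve_1$. By continuity, it holds on the whole interval of existence. By Lemmas \ref{lem:energy} and \ref{lem:lwp}, this interval is $[0,\infty)$, and \eqref{thm:decay} follows.

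It remains to prove \eqref{thm:scat}. By \eqref{TT} and Lemma \ref{lem:impr}, for $t'\ge t$,
\[
\Big\|\int_t^{t'}e^{-is\La}\nabla k\,ds\Big\|_{H^m}^2\ls\ve^2\int_t^\infty\!\!\int_t^\infty\frac{dsds'}{\w{s-s'}\w{s}\w{s'}}\ls\ve^2\frac{\ln(2+t)}{\w{t}}.
\]
Together with \eqref{Veq} and \eqref{Fbound}, this shows that $e^{-it\La}V(t)$ converges in $H^m$ to a gradient field $V_\infty$. Since $\|\Q\dive\cB\|_{H^m}\ls\ve^2\w{t}^{-3/4}$, we obtain
\[
\|u_+(t)-e^{it\La}V_\infty\|_{H^m}\ls\ve\w{t}^{-1/2}\ln^{1/2}(2+t).
\]
Set $E^+=\La^{-1}\im(e^{it\La}V_\infty)$. The last bound controls $u-E^+$ in $H^{m+1}$ and $\p_t(u-E^+)$ in $H^m$. On $\cK$ we have $E=u$, $\rho=\dive u$ and $v=-\p_tu-\QK(\rho v)$. By \eqref{thm:decay}, $\|\rho v\|_{H^m(\cK)}\ls\ve^2\w{t}^{-3/4}$. This proves \eqref{thm:scat}.
\end{proof}

\end{document}
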